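\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\FKM}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\wH}{\widehat H}
\newcommand{\wA}{\widehat A}
\newcommand{\wG}{\widehat G}
\newcommand{\wP}{\widehat P}
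\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pty}{par}

\title[Conductance and the Fu-Kane-Mele index]{Conductance and the Fu-Kane-Mele Index\\[1mm] in Topological Insulators:\\[1mm] Quantization in Disordered Hall Bars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Fu-Kane-Mele index of a $2$-dimensional time-reversal-symmetric insulator is a transport coefficient. We consider finite-range lattice Hamiltonians with an Anderson potential and a non-degenerate hopping term that does not conserve spin. At every Fermi energy in a spectral or mobility gap, the Landauer conductance of a finite two-terminal sample equals $2e^2/h$ times the index, up to an error that is exponentially small in the size of the sample. The conductance matrix of a Hall bar with any number of terminals is quantized in the same sense. The disorder may be arbitrarily weak, the contacts may have any strength, and the Kane-Mele model with Rashba coupling is covered.

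The main step is a rigidity property at fixed energy: a disordered edge that conducts two channels in the same direction must conserve a component of the spin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the Quantum Hall Effect, an integer attached to the bulk of a sample can be read on an instrument, because the Chern number is the Hall conductance \cite{TKNN,BES}. Time-reversal-symmetric insulators carry instead an invariant with values in $\Z_2$, the Fu-Kane-Mele (FKM) index \cite{KM1,KM2,FK}. Marcelli, Panati and Tauber \cite{MPT} posed the problem of relating this index quantitatively to an observable. They examined the spin conductance and the spin conductivity, and proved that the Kubo-like terms of the two agree in periodic insulators. It has since turned out that these coefficients do not give the answer: when spin is not conserved, the spin conductivity is well defined \cite{MPTe} but is not quantized \cite{MU,FM}.

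The experiments point to another candidate, the \emph{charge} conductance of a sample with metallic contacts. Quantized values were observed in HgTe quantum wells, in both local and non-local configurations \cite{Konig,Roth}. The accepted explanation is that an edge of a non-trivial insulator carries one perfectly conducting channel in each direction, while disorder localizes all the others \cite{KM2,AS,Bardarson}. Two difficulties stand between this picture and a theorem.

The first is that topology fixes only the \emph{parity} of the number of channels. This is the content of the bulk-edge correspondence \cite{GP,FSSWY,DSZ}, which also holds in a mobility gap \cite{BSS}. It yields lower bounds, such as the existence of absolutely continuous edge spectrum \cite{BC} and of transmission through a compactly supported perturbation \cite{BW}; see \cite{BY} for Chern insulators in a mobility gap. An upper bound is a statement about Anderson localization, and it must hold in the presence of a channel that is not localized. The closest results concern effective models of the edge. Sadel and Schulz-Baldes \cite{SSB} showed that one channel survives for quasi-one-dimensional random Dirac operators with an odd number of efficiently coupled channels. Bal \cite{Bal} obtained the same picture for Dirac interfaces in a diffusion approximation. Both work with finite transfer or scattering matrices, which a disordered half-plane does not provide.

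The second difficulty is that a conductance is measured on a finite sample, with contacts, at a given Fermi energy. Edge indices and spectral types refer to an infinite half-plane and to an interval of energies. Formulas for topological invariants in terms of a reflection matrix are known \cite{FHA,SBT}, but they do not determine how much is transmitted.

\medskip

In this paper we overcome both difficulties for independent electrons on a lattice. The Hamiltonian is a periodic finite-range term plus an Anderson potential, and the Fermi energy $E$ lies in a spectral or mobility gap. Apart from a non-degeneracy condition on the bonds, we only ask that no component of the spin be conserved. Our results are the following.
\begin{enumerate}[label={\rm(\alph*)}]
\item The two-terminal conductance of an $L\times W$ sample, in units of $e^2/h$, satisfies
\[
\Ex\,\big|T_{12}-2\,\FKM(E)\big|\le C\,(LW)^p\,\ee^{-c\min(L,W)},
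\]
where $\FKM(E)\in\{0,1\}$ is the FKM index. With more terminals, the conductance matrix is $\FKM(E)$ times the adjacency matrix of the contacts, up to a similar error (Theorem~\ref{thm:main}).
\item The Green function between two distant cross-sections of an edge is exponentially close to a matrix of rank at most one (Theorem~\ref{thm:edge}).
\end{enumerate}
Thus the violation of spin conservation, which spoils the quantization of spin transport, is what makes charge transport measure the index.

\medskip

The proof of (b) has two parts. In Section~\ref{sec:machinery} we prove a finite-size criterion for the \emph{minors} of the Green function. It builds on the fractional moment method \cite{AM,AG}, on its finite-volume criteria \cite{ASFH}, and on the resampling idea of \cite{AENSS}. In Section~\ref{sec:rigidity} we verify the criterion. If it failed, a limit of the Green function would produce a stationary family of edge states with two right-moving channels. We show that such a family determines a non-random spin axis at every site, and that the Hamiltonian conserves it. The limit is taken in the spirit of the metastates of Aizenman and Wehr \cite{AWehr}. The principle that stationary extended states cannot be backscattered goes back to Kotani \cite{Kotani} and Ledrappier \cite{Ledrappier}.

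Section~\ref{sec:proofs} deduces (a). Kramers degeneracy of the transmission eigenvalues \cite{Bardarson} shows that the remaining channel is either closed or perfectly open. We identify the two cases with the values of the index by coupling the edge to that of a Kane-Mele insulator.

\section{Setting and main results}\label{sec:setting}

The electrons move on the crystal $\mathcal C=\Z^2\times\{1,\dots,N\}$, whose points we call \emph{vertices}. We write $(x_1,x_2)$ for the cell of a vertex $x$, call $x_2$ its \emph{height}, and set $|x-y|=\max_j|x_j-y_j|$. The Hilbert space is $\ell^2(\mathcal C;\C^2)$, where $\C^2$ describes the spin. An operator $A$ has $2\times2$ blocks $A(x,y)$. For sets of vertices $X,Y$ we write $A_{XY}=\chi_XA\chi_Y$, where $\chi_X$ is the characteristic function. The singular values of a matrix are $\mu_1\ge\mu_2\ge\dots$

Let $\mathbf s=(s_x,s_y,s_z)$ be the Pauli matrices. Time reversal $\Theta$ is complex conjugation followed by $\iu s_y$, so that $\Theta^2=-1$. A $2\times2$ matrix commuting with $\Theta$ is called a \emph{quaternion}; it is either zero or invertible. The letters $C,c,p$ denote positive constants that may change from line to line.

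\begin{assumption}\label{ass:H}
The Hamiltonian $H=H_0+V$ and the Fermi energy $E$ satisfy the following.
\begin{enumerate}[label={\rm(H$_\arabic*$)}]
\item $H_0$ is self-adjoint and periodic, commutes with $\Theta$, and has range $r\ge1$, namely $H_0(x,y)=0$ for $|x-y|>r$.
\item $V$ is multiplication by independent real random variables $v_x$. Their laws are periodic in $x$ and have bounded densities with compact support.
\item The Green function $G_H=(H-E-\iu\eta)^{-1}$ satisfies
\[
\Ex\norm{G_H(x,y)}^{1/2}\le C\ee^{-c|x-y|}\qquad\text{for all }x,y\text{ and all }\eta\in(0,1].
\]
\end{enumerate}
\end{assumption}

Condition (H$_3$) is the usual mobility gap condition \cite{AG}, imposed at the single energy $E$. By the Combes-Thomas estimate it holds whenever $E$ lies in a spectral gap.

Let $P=\chi_{(-\infty,E)}(H)$, and let $U$ be multiplication by $(x_1+\iu x_2)/|x_1+\iu x_2|$, with $U=1$ in the cell at the origin. Under Assumption~\ref{ass:H} the commutator $[P,U]$ is almost surely compact \cite{AG}. The \textbf{FKM index} is
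\begin{equation}\label{eq:index}
\FKM(E)=\dim\ker\big(PUP+1-P\big)\bmod 2\ \in\{0,1\}.
\end{equation}
This is the standard extension of the periodic invariant to disordered systems \cite{SB,KK,FSSWY}. We use the following fact from \cite{SB}: among Fredholm operators $F$ with $\Theta F\Theta^{-1}=F^*$, the parity of $\dim\ker F$ is unchanged by norm-continuous deformations and by compact perturbations.

\begin{definition}\label{def:mixing}
Let $\Omega$ be a half-plane. A self-adjoint operator $\wH_0$ on $\ell^2(\Omega;\C^2)$ that commutes with $\Theta$ is \textbf{spin-mixing} if
\begin{enumerate}[label={\rm(M$_\arabic*$)}]
\item $\rank(\wH_0)_{XY}>2$ for every partition $\Omega=X\sqcup Y$ into sets with at least two vertices each;
\item there are no unit vectors $\mathbf n(x)\in\R^3$ such that $\wH_0$ commutes with $\bigoplus_x\mathbf n(x)\cdot\mathbf s$.
\end{enumerate}
\end{definition}

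Condition (M$_1$) says that no part of the crystal is attached to the rest through a single Kramers pair. Condition (M$_2$) says that no spin component is conserved, even after a local change of spin axes.

\begin{assumption}\label{ass:mix}
The restrictions of $H_0$ to the four half-planes $\{\pm x_j\ge1\}$ are spin-mixing.
\end{assumption}

In Appendix~\ref{app:KM} we verify this for the Kane-Mele model with non-zero Rashba coupling.

\begin{definition}
A \textbf{Hall bar} is a rectangle $R=\{1\le x_1\le L,\ 1\le x_2\le W\}$ with disjoint \textbf{contacts} $\K_1,\dots,\K_d\subset R$. Two of the contacts consist of the first $r$ and the last $r$ columns. The others, if any, are \textbf{probes}: each is the part of the lowest or of the highest $r$ rows lying over an interval of columns. The \textbf{gaps} are the maximal segments of the rows $x_2=1$ and $x_2=W$ that meet no contact. The bar has \textbf{scale} $m$ if $W\ge m$ and every probe and every gap is at least $m$ columns long. For $i\ne j$, we denote by $g_{ij}$ the number of gaps that join $\K_i$ to $\K_j$.
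\end{definition}

So $g_{12}=2$ if $d=2$, while for $d\ge3$ the matrix $(g_{ij})$ is the adjacency matrix of a cycle.

To each vertex of $\K=\bigcup_j\K_j$ we attach a semi-infinite wire with unit hopping and band centre $E$, through a bond of strength $\sqrt\gamma$, where $\gamma>0$. At energy $E$ the wires act as the potential $-\iu\gamma\chi_\K$. The scattering matrix \cite{FL} and the transmission coefficients are
\begin{equation}\label{eq:S}
S=1+2\iu\gamma\,\chi_\K\big(H_{RR}-E-\iu\gamma\chi_\K\big)^{-1}\chi_\K,\qquad T_{ij}=\tr\big(S_{\K_i\K_j}^*S_{\K_i\K_j}\big).
\end{equation}
The inverse exists almost surely, because its determinant is a non-zero polynomial in the $v_x$. The matrix $S$ is unitary on $\ell^2(\K;\C^2)$ and satisfies $\Theta S\Theta^{-1}=S^*$. By the Landauer-B\"uttiker formula \cite{Buttiker,AJPP}, small voltages $\phi_j$ at the contacts drive the currents $\frac{e^2}{h}\sum_jT_{ij}(\phi_i-\phi_j)$ at zero temperature.

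\begin{theorem}[The conductance is the FKM index]\label{thm:main}
Let Assumptions~\ref{ass:H} and \ref{ass:mix} hold and let $\gamma>0$. Then $\FKM(E)$ is almost surely constant, and there are $C,c,p>0$ such that, for every Hall bar of scale $m$ and all $i\neq j$,
\begin{equation}\label{eq:main}
\Ex\,\big|T_{ij}-g_{ij}\,\FKM(E)\big|\le C\,(LW)^p\,\ee^{-cm}.
\end{equation}
\end{theorem}

The second result concerns the half-plane $\Omega=\{x_2\ge1\}$; it applies to the other three after a relabelling of the coordinates. Let $\wH_0$ be $(H_0)_{\Omega\Omega}$, to which we may add a \emph{boundary term}. By this we mean a self-adjoint operator commuting with $\Theta$ that acts inside each cell of the row $x_2=1$, in the same way for all these cells. An \textbf{edge operator} is
\[
\wA=\wH-\iu\Gamma-E-\iu\eta,\qquad \wH=\wH_0+V,\qquad \eta\in(0,1],
\]
where $\Gamma=0$ (\textbf{free edge}) or $\Gamma=\gamma\chi_{\{x_2\le r\}}$ (\textbf{absorbing edge}). We set $\wG=\wA^{-1}$ and introduce the layers $M_n=\{x\in\Omega:\ n-r<x_1\le n+r\}$. For $k\in\{1,2\}$ let
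\[
q_k(n,\eta)=\sup\ \Ex\,|\Delta|^{1/4},
\]
where the supremum is over all $k\times k$ minors $\Delta$ of $\wG_{M_nM_0}$ in the basis labelled by vertex and spin.

\begin{theorem}[At most one channel]\label{thm:edge}
Let Assumption~\ref{ass:H} hold and let $\wH_0$ be spin-mixing. Then, uniformly in $\eta\in(0,1]$:
\begin{enumerate}[label={\rm(\arabic*)}]
\item for the free edge, $q_2(n,\eta)\le C\ee^{-cn}$ for all $n\ge0$;
\item for the absorbing edge, $\Ex\|\wG(x,y)\|^{1/2}\le C\ee^{-c|x-y|}$ for all $x,y\in\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
We add some comments on these statements.
\begin{enumerate}
\item By the Borel-Cantelli lemma, the conductance of an $L\times L$ sample with two terminals converges almost surely to $2\FKM(E)\,e^2/h$. For $\FKM(E)=1$, a bar with two probes on each side behaves as a ring of six resistors $h/e^2$. This gives the two-terminal and four-terminal resistances $3h/2e^2$ and $h/2e^2$ of \cite{Roth}.
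\item Some non-degeneracy condition is necessary. Two uncoupled copies of a non-trivial insulator have index $0$, but their conductance tends to $4e^2/h$ by the theorem applied to each copy.
\item No function of the spin conductivity $\sigma_K^{s_z}$ of \cite{MPT} can replace the conductance. Take a periodic insulator that conserves $s_z$, and rotate all spins by an angle $\theta$ about the $y$-axis. The index does not change. The coefficient $\sigma_K^{s_z}$ is multiplied by $\cos\theta$, since it is linear in the spin operator and the analogous coefficient of $s_x$ vanishes by symmetry. Starting from spin Chern numbers $1$ and $2$, one finds the same interval of values in both phases.
\item The constants in \eqref{eq:main} come from a compactness argument and are not explicit. Interactions and hopping of infinite range are not treated.
\end{enumerate}
\end{remark}

\section{Machinery: fractional moments of minors}\label{sec:machinery}

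In this section only Assumption~\ref{ass:H} is used, and all constants are independent of $\eta$. We first recall three standard facts.

Let $A,A'$ be operators on two sets of vertices, with inverses $G,G'$. Let $\chi$ be the characteristic function of a common subset, regarded as a map between the two spaces. Then the \emph{geometric resolvent identity} holds:
\begin{equation}\label{eq:gri}
G\chi-\chi G'=G\,(\chi A'-A\chi)\,G'.
\end{equation}
All the resolvents below satisfy \emph{reciprocity}, $\Theta G\Theta^{-1}=G^*$. Hence $G_{XY}$ and $G_{YX}$ have the same singular values, and their minors have the same moduli. Finally, if $\im A\le-\eta$ and the hopping is bounded and of range $r$, the Combes-Thomas estimate gives $\norm{G(x,y)}\le2\eta^{-1}\ee^{-c\eta|x-y|}$.

The next lemma is the a priori bound of the fractional moment method \cite{AM,AENSS}. We include a proof in the form that we need.

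\begin{lemma}\label{lem:apriori}
Let $A_0$ be a bounded non-random operator on some set of vertices, with $\im A_0\le-\eta<0$, and let $G=(A_0+V)^{-1}$. For $s\in(0,1)$, the average of $\norm{G(x,y)}^s$ over $v_x,v_y$ is at most $C_s$. Moreover $\Ex\tr\im G(x,x)\le C$. The constants do not depend on $A_0$.
\end{lemma}

\begin{proof}
Write $v_x=t$, and $v_y=t+t'$ if $y\ne x$. By the Schur complement formula, the restriction of $G$ to $\{x,y\}$ is $(M+t)^{-1}$, where $M$ has size at most $4$, does not depend on $t$, and satisfies $\im M<0$. Bring $M$ to triangular form by a unitary, with diagonal entries $\lambda_i$. Since $\im M<0$, we have $|M_{ij}|\le2|\im\lambda_i\,\im\lambda_j|^{1/2}$ for $i<j$. Put $\Lambda=\operatorname{diag}|\lambda_i+t|$. Then $\Lambda^{-1/2}(M+t)\Lambda^{-1/2}$ is triangular, with unimodular diagonal and bounded entries. Therefore $\|(M+t)^{-1}\|\le C\max_i|\lambda_i+t|^{-1}$, and integration over $t,t'$ gives the first claim. The second follows from $\int_\R\im(\lambda_i+t)^{-1}\,dt=\pi$.
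\end{proof}

Entries of $G$ thus have bounded moments of all orders below $1$, and $2\times2$ minors of all orders below $1/2$. By H\"older's inequality, an exponential bound on one of these moments implies an exponential bound on each of the others. We refer to this as \emph{interpolation}.

\begin{lemma}\label{lem:height}
Let $\wG$ be the inverse of $\wA-\iu\chi_F$, where $\wA$ is an edge operator and $F\subset\{1\le x_2\le h\}$ may be empty. Then $\Ex\|\wG(x,y)-G_H(x,y)\|^{1/2}\le C_h\ee^{-c\max(x_2,y_2)}$. In particular
\begin{equation}\label{eq:height}
\Ex\|\wG(x,y)\|^{1/2}\le C_h\big(\ee^{-c|x-y|}+\ee^{-c\max(x_2,y_2)}\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:gri} with $\chi=\chi_\Omega$ we have $G_H\chi-\chi\wG=G_HK\wG$. Here $K$ is bounded, has range $r$, and is supported in $\{|x_2|\le h+r\}$. By the Cauchy-Schwarz inequality, (H$_3$) and Lemma~\ref{lem:apriori}, the moment of order $1/4$ of the $(x,y)$ block is at most $C\sum_{|u_2|\le h+r}\ee^{-c|x-u|}\le C_h\ee^{-cx_2}$. Reciprocity gives the same bound with $y_2$, and interpolation concludes the proof.
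\end{proof}

\begin{proposition}[Finite-size criterion]\label{prop:criterion}
For every edge operator and $k\in\{1,2\}$ there is $\varepsilon_*>0$ with the following property. Suppose that $q_k(n_0,\eta)\le\varepsilon_*$ for some $n_0\ge2r$ and all sufficiently small $\eta$. Then $q_k(n,\eta)\le C\ee^{-cn}$ for all $n\ge0$ and $\eta\in(0,1]$. If $k=1$, then also
\begin{equation}\label{eq:edgeloc}
\Ex\|\wG(x,y)\|^{1/2}\le C\ee^{-c|x-y|}\qquad\text{for all }x,y\in\Omega,\ \eta\in(0,1].
\end{equation}
\end{proposition}

\begin{proof}
For $\eta$ bounded away from zero the claims follow from the Combes-Thomas estimate. So fix a small $\eta$ and write $q(n)=q_k(n,\eta)$.

\emph{Step 1: sums over heights.} Consider the block of $\wG$ between two layers $M_a$ and $M_{a\pm n}$. Fix the $k$ rows, or the $k$ columns, of a minor $\Delta$, and sum $\Ex|\Delta|^{1/4}$ over the remaining indices. Let $Q(n)$ be the supremum of all such sums. Each term is at most $q(n)$. It is also at most $C\ee^{-c\lambda}$ if the height of one summed index is at distance at least $\lambda$ from $0$ and from the heights of the fixed indices; this follows from \eqref{eq:height} and the Cauchy-Schwarz inequality. At most $C\lambda^2$ terms have no such index. Hence
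\begin{equation}\label{eq:Q}
Q(n)\le C\big(\lambda^2q(n)+\ee^{-c\lambda}\big)\qquad\text{for all }\lambda\ge1.
\end{equation}
In particular $Q(n)\le C$.

\emph{Step 2: factorization.} Let $\wA^-$ be obtained from $\wA$ by replacing the potentials in $\{x_1>-r\}$ with independent copies. Let $\wA^+$ be obtained by replacing those in $\{x_1\le r\}$ with further independent copies. Their inverses $\wG^\pm$ have the same law as $\wG$. They are independent of each other and of the original potentials in $M_0$.

Put $\chi=\chi_{\{x_1\le0\}}$ and $\chi^\perp=1-\chi$. The operators $K^-=\wA^-\chi-\chi\wA$ and $K^+=\chi^\perp\wA^+-\wA\chi^\perp$ are bounded, have range $r$, and are supported in $M_0\times M_0$. By \eqref{eq:gri},
\[
\chi\wG=\wG^-\chi+\wG^-K^-\wG,\qquad \wG\chi^\perp=\chi^\perp\wG^++\wG K^+\wG^+.
\]
For $n,n'\ge2r$ it follows that
\[
\wG_{M_{-n}M_{n'}}=\wG^-_{M_{-n}M_0}\;Z\;\wG^+_{M_0M_{n'}},\qquad Z=K^-\big(\chi^\perp+\wG K^+\big).
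\]
Expand a minor of this product by the Cauchy-Binet formula and use $|\sum a_i|^{1/4}\le\sum|a_i|^{1/4}$. Average first over the original potentials in $M_0$. Only $Z$ depends on them, and by Lemma~\ref{lem:apriori} each of its minors contributes at most a constant. The other two factors are independent. Thus
\begin{equation}\label{eq:submult}
q(n+n')\le C\,Q(n)\,Q(n').
\end{equation}

\emph{Step 3: iteration.} By \eqref{eq:Q} with $\lambda$ proportional to $a$, and by \eqref{eq:submult}, there is $C_1$ such that $q(n)\le\ee^{-a}$ with $a\ge1$ implies $q(2n)\le C_1a^4\ee^{-2a}$. Put $a_j=2^j+8j+a_*$. Since $\log a_j\le j\log2+\log(9+a_*)$, we can fix $a_*$ so large that
\[
2a_j-4\log a_j-\log C_1\ge a_{j+1}\qquad\text{for all }j\ge0.
\]
With $\varepsilon_*=\ee^{-a_0}$, induction gives $q(2^jn_0)\le\ee^{-2^j}$. For $n\ge n_0+2r$, take the largest $j$ with $2^jn_0\le n-2r$. Then $q(n)\le CQ(2^jn_0)\le C\ee^{-cn}$ by \eqref{eq:submult} and \eqref{eq:Q}.

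For $k=1$, this bound and interpolation give \eqref{eq:edgeloc} when $|x_1-y_1|=|x-y|$. Otherwise $\max(x_2,y_2)\ge|x-y|$, and \eqref{eq:height} applies.
\end{proof}

\section{Rigidity properties of stationary edge states}\label{sec:rigidity}

This section is devoted to the proof of the following statement.

\begin{proposition}\label{prop:soft}
Under the hypotheses of Theorem~\ref{thm:edge}, let $k=2$ for the free edge and $k=1$ for the absorbing edge. Then $q_k(n,\eta)\to0$ as $(n,\eta)\to(\infty,0)$.
\end{proposition}

We suppose that the proposition is false and derive a contradiction. Let $\omega=(v_x)_{x\in\Omega}$. Call $x\ne y$ \emph{neighbours} if $\wH_0(x,y)\ne0$. The resulting graph is connected. Indeed, (M$_1$) excludes a proper component with at least two vertices, and it excludes isolated vertices because their horizontal translates would be isolated too.

The current through a vertical cut is
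\[
J_n=\iu\,[\wH_0,\chi_{\{x_1>n\}}].
\]
It is supported in $M_n\times M_n$, and $\Theta J_n\Theta^{-1}=-J_n$. A \emph{positive kernel} is a family of $2\times2$ blocks $\sigma(x,y)$, $x,y\in\Omega$, such that $\sigma_{BB}\ge0$ for all finite $B$. Its rank is the supremum of the ranks of the $\sigma_{BB}$.

\begin{lemma}\label{lem:limit}
There is a random positive kernel $\sigma$, defined jointly with $\omega$, with the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item The law of $(\omega,\sigma)$ is invariant under horizontal translations, and $\Ex\tr\sigma(x,x)\le C$.
\item $(\wH-\iu\Gamma-E)\,\sigma=0$.
\item For every finite $B$ one has $\sigma_{BB}=\Phi\Phi^*$ with $\Phi=(D+V_{BB})^{-1}u$. The pair of random matrices $(D,u)$ is independent of $V_{BB}$. Moreover $D(x,y)=\wH_0(x,y)$ if $x\ne y$ and $B$ contains all neighbours of $x$.
\item For the absorbing edge, $\sigma(x,x)=0$ when $x_2\le r$, and $\Pb(\sigma\ne0)>0$. For the free edge, $\sigma$ commutes with $\Theta$, and $\Pb(\rank\sigma\ge4)>0$.
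\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence $(n,\eta)\to(\infty,0)$ along which $q_k(n,\eta)\ge\varepsilon>0$. We pass to subsequences without notice. By \eqref{eq:height}, there is $h$ such that minors involving a vertex above height $h$ eventually contribute less than $\varepsilon/2$. Let $F=M_0\cap\{x_2\le h\}$ and $F'=M_n\cap\{x_2\le h\}$. By Lemma~\ref{lem:apriori} the $\frac14$-th powers of the minors are uniformly integrable, so $\mu_k(\wG_{F'F})$ does not tend to zero in probability.

\emph{Step 1: two point contacts.} Put
\[
A=\wA-\iu\chi_{F\cup F'},\qquad G=A^{-1},\qquad G^F=(\wA-\iu\chi_F)^{-1},\qquad \Xi=G\chi_F .
\]
The resolvent identity, used twice, gives
\[
\wG_{F'F}=\big(1-\iu G^F_{F'F'}\big)\,G_{F'F}\,\big(1-\iu\wG_{FF}\big).
\]
The outer factors are tight by Lemma~\ref{lem:apriori}. So there is $\delta>0$ with $\Pb(\mu_k(G_{F'F})\ge\delta)\ge\delta$ along the sequence.

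With $w=\eta+\Gamma+\chi_{F\cup F'}$ we have $\im G=GwG^*=G^*wG$. In particular $\norm{G_{FF}}\le1$ and $\Xi^*\Gamma\,\Xi\le1$. Let $a$ be a cut between $F$ and $F'$, and let $\chi=\chi_{\{x_1>a\}}$. For $\varphi=\Xi f$ we have $\chi A\varphi=0$, whence
\begin{equation}\label{eq:current}
\langle\varphi,J_a\varphi\rangle=2\im\langle\chi\varphi,\wH\varphi\rangle=2\langle\varphi,\chi w\varphi\rangle\ge2\norm{G_{F'F}f}^2.
\end{equation}
Define $\sigma=\im G$ for the free edge and $\sigma=\Xi\Xi^*$ for the absorbing edge. In both cases $\Xi\Xi^*\le\sigma\le\im G$. Also $\sigma=Gw_0G^*$, where $w_0$ is a non-random multiplication operator with $0\le w_0\le\eta$ outside $F\cup F'$.

For finite $B$, the Schur complement formula gives
\[
\chi_BG=(D+V_{BB})^{-1}\big(\chi_B-A_{BB^c}(A_{B^cB^c})^{-1}\big),
\]
where $D=A_{BB}-V_{BB}-A_{BB^c}(A_{B^cB^c})^{-1}A_{B^cB}$. Neither $D$ nor the last bracket depends on $V_{BB}$. Hence (c) holds before the limit, with $u=\big((D+V_{BB})\sigma_{BB}(D+V_{BB})^*\big)^{1/2}$.

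\emph{Step 2: the limit.} Choose $a$ uniformly among the integers in $[n/3,2n/3]$, independently of $\omega$, and translate everything so that the cut $a$ moves to $0$. The law of $\omega$ is unchanged. By Lemma~\ref{lem:apriori}, the blocks of $\sigma$ and $\Xi$ are tight, and so are the matrices $D$ and $u$ for each $B$. Along a subsequence, all these objects converge in law jointly with $\omega$. We denote the limits by the same letters.

Property (a) follows from the averaging over $a$ and from Fatou's lemma. Property (b) follows from $A\sigma=w_0G^*$, since $\eta\to0$ and $F,F'$ recede to infinity. Independence is preserved in the limit, and $D+V_{BB}$ is almost surely invertible, so (c) holds.

By Lemma~\ref{lem:height}, the contribution of large heights to $\Xi^*J_0\Xi$ is uniformly small in probability. So this finite matrix converges too. By \eqref{eq:current}, with probability at least $\delta$ its limit has $k$ positive eigenvalues. On this event, the range of $\Xi$ contains a $k$-dimensional space $\mathcal E$ on which $J_0$ is positive definite. Since $\Xi\Xi^*\le\sigma$, we have $\sigma\ne0$ there.

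For the absorbing edge, $\Xi^*\Gamma\,\Xi\le1$ shows that $\Ex\tr\sigma(x,x)=O(1/n)$ before the limit when $x_2\le r$. This proves (d) in that case. For the free edge, $\im G$ commutes with $\Theta$ by reciprocity. The form $J_0$ is negative definite on $\Theta\mathcal E$, so $\mathcal E+\Theta\mathcal E$ has dimension $4$. Its restriction to any finite $B$ lies in the range of $\sigma_{BB}$. Hence $\rank\sigma\ge4$ on the event above.
\end{proof}

\begin{lemma}\label{lem:nondeg}
The following statements hold almost surely.
\begin{enumerate}[label={\rm(\roman*)}]
\item Let $b=(b(y))_{y\in\Omega}$ be a given non-random row of quaternions with finite support. If $b\,\sigma=0$, then $\sigma(y,y)=0$ whenever $b(y)\ne0$.
\item Either $\sigma=0$, or $\sigma(x,x)\ne0$ for all $x$.
\item For the free edge, if $\rank\sigma\ge4$, then the restriction of $\sigma$ to any two distinct vertices is an invertible $4\times4$ matrix.
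\end{enumerate}
\end{lemma}

\begin{proof}
The law of $V_{BB}$ is absolutely continuous. By Lemma~\ref{lem:limit}(c), we may therefore condition on $(D,u)$ and apply Lemma~\ref{lem:generic} of Appendix~\ref{app:generic}. Part (a) of that lemma gives (i).

If $\sigma(x,x)=0$, then $\sigma(x,\cdot)=0$ by positivity. The equation in Lemma~\ref{lem:limit}(b) at the vertex $x$ becomes $\sum_{y\ne x}\wH_0(x,y)\sigma(y,\cdot)=0$. By (i), $\sigma(y,y)=0$ for all neighbours $y$ of $x$. As the graph is connected, (ii) follows.

To prove (iii), fix $x$. By (ii) and Kramers degeneracy, the restriction of $\sigma$ to $\{x,z\}$ has rank $2$ or $4$. Let $X\ni x$ be the set of those $z$ for which the rank is $2$, and let $Y=\Omega\setminus X$. Lemma~\ref{lem:generic}(b) gives $\rank D_{X\cap B,Y\cap B}\le2$ for every finite $B\ni x$. Letting $B$ grow, we obtain $\rank(\wH_0)_{XY}\le2$.

Since $\rank\sigma>2$, some non-zero finite combination $\varphi$ of the columns of $\sigma$ vanishes at $x$. It then vanishes on all of $X$. As $(\wH-E)\varphi=0$, it cannot be supported at a single vertex, because the equation would fail at a neighbour. So $Y$ has at least two vertices, and (M$_1$) forces $X=\{x\}$.
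\end{proof}

For the absorbing edge, Lemma~\ref{lem:nondeg}(ii) contradicts Lemma~\ref{lem:limit}(d), and Proposition~\ref{prop:soft} is proved. From now on the edge is free.

Let $\rho=\Ex[\sigma\,|\,\omega]$. This positive kernel is a function of $\omega$ alone and is covariant under horizontal translations. It commutes with $\Theta$ and satisfies $(\wH-E)\rho=0$. By ergodicity, $\Pb(\rank\sigma\ge4\,|\,\omega)$ is a positive constant. So by Lemma~\ref{lem:nondeg}(iii), almost surely the restriction of $\rho$ to any two distinct vertices is invertible.

Let $\h$ be the Hilbert space of functions $\Omega\to\C^2$ with reproducing kernel $\rho$. Thus $\rho(x,y)=\Psi_x\Psi_y^*$, where $\Psi_x\varphi=\varphi(x)$. Every $\varphi\in\h$ solves $(\wH-E)\varphi=0$, and $\Theta$ acts antiunitarily on $\h$. Moreover,
\begin{equation}\label{eq:onto}
(\Psi_x,\Psi_z)\colon\h\to\C^2\oplus\C^2\quad\text{is onto for all }x\ne z.
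\end{equation}

The elements of $\h$ are confined to the edge. Indeed, $\Ex\norm{\Psi_x}^2\le C$, so they almost surely grow at most polynomially. Extend the potential independently to the whole plane, and extend $\varphi\in\h$ by zero. With $K$ as in the proof of Lemma~\ref{lem:height}, we then have $\varphi=-G_H(K+\iu\eta)\varphi$. By (H$_3$) and the Cauchy-Schwarz inequality,
\[
\Ex\norm{\Psi_x}^{1/4}\le C\ee^{-cx_2}+C\eta^{1/4}
\]
for every $\eta\in(0,1]$. Letting $\eta\to0$, we see that the restriction map $\Psi_{(n)}\colon\h\to\ell^2(M_n;\C^2)$ is almost surely Hilbert-Schmidt.

We may therefore define the self-adjoint operator $\J=\Psi_{(n)}^*J_n\Psi_{(n)}$ on $\h$. By current conservation it does not depend on $n$. Let $\Pi_+,\Pi_-,\Pi_0$ be its spectral projections for $(0,\infty)$, $(-\infty,0)$, $\{0\}$, and let $\h_+,\h_-,\h_0$ be their ranges. Since $\Theta\J\Theta^{-1}=-\J$, we have $\h_-=\Theta\h_+$.

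\begin{lemma}[Absence of backscattering]\label{lem:back}
Let $\omega'$ be obtained from $\omega$ by resampling the potential on a finite set $B$, and mark with a prime the objects associated with $\omega'$. Put
\[
\mathcal B=\sum_{x\in B}(v'_x-v_x)\,\Psi_x^*\Psi'_x\colon\h'\to\h.
\]
Then almost surely $\Pi_-\mathcal B\,\Pi'_+=0$ and $\Pi_0\mathcal B=0$.
\end{lemma}

\begin{proof}
Consider the Wronskians $\W_n=\Psi_{(n)}^*J_n\Psi'_{(n)}$. For $a<n$ we have $J_a-J_n=\iu[\wH,\chi]$ with $\chi=\chi_{\{a<x_1\le n\}}$. For $\varphi\in\h$ and $\varphi'\in\h'$, the eigenvalue equations give
\[
\langle\varphi,(J_a-J_n)\varphi'\rangle=\iu\,\langle\varphi,\chi(V'-V)\varphi'\rangle .
\]
Hence $\W_n$ takes a constant value $\W_+$ to the right of $B$ and a constant value $\W_-$ to its left, and $\W_--\W_+=\iu\mathcal B$.

Let $\rho_n=\Psi_{(n)}\Psi_{(n)}^*=\rho_{M_nM_n}$. From the definitions,
\begin{align*}
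\J\W_n-\W_n\J'&=\Psi_{(n)}^*J_n\,(\rho_n-\rho'_n)\,J_n\Psi'_{(n)},\\
\J^2-\W_n\W_n^*&=\Psi_{(n)}^*J_n\,(\rho_n-\rho'_n)\,J_n\Psi_{(n)}.
\end{align*}
Now $\rho_0$ is a measurable function of $\omega$ with values in the trace class, which is separable. So it can be approximated in probability by functions of finitely many $v_x$. By covariance, and since $\omega$ and $\omega'$ have the same law and agree outside $B$, it follows that $\norm{\rho_n-\rho'_n}\to0$ in probability as $n\to\pm\infty$. The laws of $\|\Psi_{(n)}\|$ and $\|\Psi'_{(n)}\|$ do not depend on $n$. So the right-hand sides tend to zero in probability, while the left-hand sides are eventually constant. Therefore
\[
\J\W_\pm=\W_\pm\J',\qquad \W_\pm\W_\pm^*=\J^2 .
\]
The first identity gives $\Pi_-\W_\pm\Pi'_+=0$, and the second gives $\Pi_0\W_\pm=0$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:soft}]
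Apply Lemma~\ref{lem:back} with $B=\{x\}$. Since $v'_x\ne v_x$ almost surely and $\Psi'_x$ is onto, we get $\Psi_x\Pi_0=0$. This holds for all $x$, so $\h_0=\{0\}$.

We also get $\Psi_x\h_-\perp\Psi'_x\h'_+$ in $\C^2$. Neither space is zero, because $\Psi_x\h_++\Theta\Psi_x\h_+=\C^2$, and likewise for $\omega'$. Hence $\ell(x)=\Psi_x\h_+$ is a line, and $\Psi_x\h_-=\Theta\ell(x)=\ell(x)^\perp$. In other words, all right-moving states have the same spin direction at $x$. The line $\ell(x)$ is a measurable function of $\omega$: it is the range of $\Psi_x\Pi_+\Psi_x^*$, which is a pointwise limit of polynomials in $\rho$ and $J_0$.

Next take $B=\{x,z\}$ with $z\ne x$. By \eqref{eq:onto}, the map $(\Psi_x,\Psi_z)$ sends $\h_-$ onto $\ell(x)^\perp\oplus\ell(z)^\perp$. Choose $\varphi\in\h_-$ with $\varphi(z)=0$ and $\varphi(x)\ne0$. Lemma~\ref{lem:back} gives $\langle\varphi(x),\varphi'(x)\rangle=0$ for all $\varphi'\in\h'_+$, so $\ell'(x)=\ell(x)$. Thus $\ell(x)$ is almost surely unchanged when $v_x$ and any other $v_z$ are resampled. By Kolmogorov's zero-one law, $\ell(x)$ is non-random.

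Let $\mathbf n(x)\cdot\mathbf s$ be equal to $1$ on $\ell(x)$ and to $-1$ on $\ell(x)^\perp$, and put $\mathcal N=\bigoplus_x\mathbf n(x)\cdot\mathbf s$. Then $\mathcal N=\pm1$ on $\h_\pm$, so $\mathcal N$ maps $\h$ into itself. Since $\mathcal N$ commutes with $V$,
\[
[\wH_0,\mathcal N]\varphi=[\wH-E,\mathcal N]\varphi=0\qquad\text{for all }\varphi\in\h .
\]
Each block row $b$ of $\iu[\wH_0,\mathcal N]$ is a non-random row of quaternions with finite support, and $\Ex[b\sigma b^*\,|\,\omega]=b\rho b^*=0$. So $b\,\sigma=0$ almost surely. By Lemma~\ref{lem:nondeg}(i),(ii) and $\Pb(\sigma\ne0)>0$, we must have $b=0$. Hence $[\wH_0,\mathcal N]=0$, which contradicts (M$_2$).
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:edge}}
By Proposition~\ref{prop:soft}, the hypothesis of Proposition~\ref{prop:criterion} holds with $k=2$ for the free edge and with $k=1$ for the absorbing edge. The two assertions follow. \qed

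\subsection{The scattering matrix of a Hall bar}\label{sec:bar}

In this subsection and the next we allow a boundary term along the gaps of the bar; it is needed in Section~\ref{sec:end}. We use only Assumption~\ref{ass:H} and the \emph{conclusions} of Theorem~\ref{thm:edge}. Precisely, we use (1) for the two horizontal half-planes with that boundary term, and (2) for the four half-planes without it.

We may assume $m\ge1000\,r$, since $T_{ij}\le CLW$ makes \eqref{eq:main} trivial otherwise. Let $\eta\in(0,\ee^{-m}]$ be arbitrary. We call a random matrix $X$ \emph{tame} if $\Ex\norm X^t\le C(LW)^p$, and \emph{negligible} if $\Ex\norm X^t\le C(LW)^p\ee^{-cm}$. Here $t,C,p,c$ are positive constants independent of the bar and of $\eta$. We write $X\approx Y$ if $X-Y$ is negligible.

By H\"older's inequality, a product of a tame and a negligible matrix is negligible. So is a sum of polynomially many terms that are negligible with the same constants. For bounded quantities we may take $t=1$.

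Let $A=H_{RR}-\iu\gamma\chi_\K-E-\iu\eta$, including the boundary term if there is one, and let $G=A^{-1}$. By Lemma~\ref{lem:apriori} and Fatou's lemma, both $G$ and its value at $\eta=0$ are tame. By the resolvent identity their difference is negligible. Hence $S\approx1+2\iu\gamma G_{\K\K}$.

Cut each contact at its midpoint into two \emph{arcs}. The $2d\ge4$ arcs form a cycle, in which two consecutive arcs either \emph{face} each other across a gap or are the halves of one contact. Call a vertex \emph{screened} if its distance from every gap is at least $m/10$. For an arc $\alpha$, let $\alpha'$ be the set of its unscreened vertices. Let $\alpha''$ be the set of its vertices within distance $m/20$ of the other half of the same contact. These two sets are disjoint.

Within distance $m/20+r$ of a screened vertex $x$, the operator $A$ coincides either with the bulk operator or with an absorbing edge operator. Let $G^\natural$ be the corresponding Green function. It decays exponentially by (H$_3$) or by Theorem~\ref{thm:edge}(2). Applying \eqref{eq:gri} to the square of radius $m/20$ around $x$, we get, for screened $x$,
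\begin{equation}\label{eq:screened}
G(x,y)\approx G^\natural(x,y)\ \text{ for all }y\in R,\qquad G(x,y)\approx0\ \text{ if }|x-y|\ge m/20 .
\end{equation}
By reciprocity the same holds for $G(y,x)$.

For a gap $g$ let $d_g(x)=\dist(x,g)$. Distinct gaps are at distance at least $m-1$. So every vertex $w$ with $|d_g(w)-m/5|\le r$ is screened, and
\begin{equation}\label{eq:shell}
G(x,w)\approx0,\quad G(w,x)\approx0\qquad\text{if }d_g(x)<m/10\ \text{ and }\ |d_g(w)-m/5|\le r .
\end{equation}

\begin{lemma}\label{lem:local}
Let $\alpha\ne\beta$ be arcs. Then $S_{\beta\alpha}\approx S_{\beta'\alpha'}$ if they face each other, $S_{\beta\alpha}\approx S_{\beta''\alpha''}$ if they are the halves of a contact, and $S_{\beta\alpha}\approx0$ otherwise.
\end{lemma}

\begin{proof}
Let $x\in\beta$ and $y\in\alpha$. If one of them is screened, \eqref{eq:screened} shows that $G(x,y)\approx0$ unless $|x-y|<m/20$. In the latter case the arcs are the halves of a contact, and $x\in\beta''$, $y\in\alpha''$.

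If neither is screened, each lies within $m/10$ of a gap. If it is the same gap, the arcs face each other and $x\in\beta'$, $y\in\alpha'$. Otherwise let $g$ be the gap near $x$, and let $\chi=\chi_{\{d_g\le m/5\}}$. Then $G(x,y)=(G[A,\chi]G)(x,y)$, which is negligible by \eqref{eq:shell}.
\end{proof}

\begin{lemma}\label{lem:rank}
If $\alpha$ and $\beta$ face each other, then $\mu_2(S_{\beta\alpha})\approx0$.
\end{lemma}

\begin{proof}
By symmetry we may assume that the gap $g$ between them lies in the row $x_2=1$, starts at column $a$, and has $\alpha$ on its left. Let $\wA$ be the free edge operator. We interpolate between $A$ and $\wA$ by an operator $A^Q$ on the quadrant $Q=\{x_1\ge1,\ x_2\ge1\}$. It is the restriction of $H-E-\iu\eta-\iu\gamma\chi_\alpha$ to $Q$, plus the boundary term in the columns $x_1\ge a$. Let $G^Q$ be its inverse, and put $n_1=a+\lfloor m/3\rfloor$ and $n_2=a+\lfloor2m/3\rfloor$.

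Let $\chi$ be the characteristic function of $R\cap\{d_g\le m/5,\ x_1\le n_2\}$. The operators $A$ and $A^Q$ coincide within distance $r$ of its support. So \eqref{eq:gri} gives
\[
G_{\beta'\alpha'}=\chi_{\beta'}\,G\,[\chi,A]\,G^Q\chi_{\alpha'} .
\]
By \eqref{eq:shell}, only the part of the commutator supported in $F_2=M_{n_2}\cap\{x_2\le m\}$ is not negligible.

Next let $\chi'=\chi_{\{x_1>n_1\}}$. The operators $A^Q$ and $\wA$ coincide in the columns $x_1\ge a$, so
\[
G^Q_{F_2\alpha'}=\chi_{F_2}\,\wG\,[\wA,\chi']\,G^Q\chi_{\alpha'} .
\]
This commutator is supported in $M_{n_1}$. By \eqref{eq:height}, heights above $2m$ give a negligible contribution. With $F_1=M_{n_1}\cap\{x_2\le2m\}$, we conclude that $S_{\beta\alpha}\approx X\,\wG_{F_2F_1}Y$ for tame $X$ and $Y$.

Finally, $\mu_2(\wG_{F_2F_1})^2\le\|\wedge^2\wG_{F_2F_1}\|$, and this norm is at most the sum of the moduli of the $2\times2$ minors. That sum is negligible by Theorem~\ref{thm:edge}(1).
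\end{proof}

We shall use Kramers degeneracy in the following form: if $Y$ is a matrix with $\Theta Y\Theta^{-1}=Y^*$, then all eigenvalues of $Y^*Y$ have even multiplicity. Indeed, on the eigenspace for $\lambda>0$, the map $\lambda^{-1/2}\Theta Y$ is antiunitary with square $-1$. The kernel has even dimension because the whole space does.

\begin{lemma}\label{lem:zeroone}
If $\alpha$ and $\beta$ face each other, then $\dist\big(\norm{S_{\beta\alpha}}^2,\{0,1\}\big)\approx0$.
\end{lemma}

\begin{proof}
Put $t=S_{\beta\alpha}$ and $Y=t\,S_{\alpha\alpha}^*S_{\alpha\beta}$. From $\Theta S\Theta^{-1}=S^*$ we get $\Theta Y\Theta^{-1}=Y^*$. Hence $\norm Y=\mu_2(Y)\le\mu_2(t)\approx0$.

No third arc is adjacent to both $\alpha$ and $\beta$. So $(S^*S)_{\alpha\beta}=0$ and Lemma~\ref{lem:local} give $S_{\alpha\alpha}^*S_{\alpha\beta}\approx-t^*S_{\beta\beta}$, and therefore $Y\approx-tt^*S_{\beta\beta}$.

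Let $\tilde\beta$ be the other half of the contact containing $\beta$. From $SS^*=1$ we get
\[
S_{\beta\beta}S_{\beta\beta}^*\approx1-tt^*-S_{\beta\tilde\beta}S_{\beta\tilde\beta}^* .
\]
Moreover $t^*S_{\beta\tilde\beta}\approx0$, because $\beta'$ and $\beta''$ are disjoint. Thus $0\approx YY^*\approx tt^*(1-tt^*)tt^*$. In particular $\norm t^4(1-\norm t^2)\approx0$, which is the claim.
\end{proof}

To compare different places on the boundary, we use a continuous version of the parity of the number of open channels. For a matrix $X$ and $\lambda\in(0,1)$, let $p_X(\lambda)\in\{0,1\}$ be the parity of the number of eigenvalues of $X^*X$ above $\lambda$. Set
\[
\pty(X)=\int_0^1p_X(\lambda)\,d\lambda .
\]
Clearly $p_{X\oplus Y}=p_X+p_Y$ modulo $2$. By Weyl's inequality for singular values, if $X\approx Y$ and the dimensions are at most $CLW$, then $\int_0^1|p_X-p_Y|\approx0$. If $\norm X\le1$ and $\mu_2(X)\approx0$, then $\pty(X)\approx\norm X^2\approx\tr X^*X$.

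Let $\alpha_1,\alpha_2$ be the halves of the left contact, and let $G^\natural$ be the Green function of the absorbing half-plane $\{x_1\ge1\}$. Put
\begin{equation}\label{eq:Z}
Z=2\iu\gamma\,G^\natural_{\alpha_2''\alpha_1''}.
\end{equation}
This matrix does not depend on the probes or on the boundary term.

\begin{proposition}\label{prop:nu}
For every bar there is a non-random number $\nu\in\{0,1\}$ such that $\pty(Z)\approx\nu$ and $T_{ij}\approx g_{ij}\,\nu$ for all $i\ne j$.
\end{proposition}

\begin{proof}
Let $\alpha$ be an arc, $\beta$ the arc that faces it, and $\tilde\alpha$ the other half of its contact. The matrix $X=S_{\K\setminus\alpha,\,\alpha}$ satisfies $X^*X=1-S_{\alpha\alpha}^*S_{\alpha\alpha}$. So $p_X=0$ by Kramers degeneracy. By Lemma~\ref{lem:local}, $X\approx S_{\beta'\alpha'}\oplus S_{\tilde\alpha''\alpha''}$ up to zero rows and columns. Hence
\[
\pty(S_{\beta\alpha})\approx\pty(S_{\tilde\alpha\alpha}).
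\]
By reciprocity, exchanging two arcs does not change $\pty$. Going around the cycle, we see that the numbers $\pty(S_{\beta\alpha})$ for all pairs of consecutive arcs agree up to negligible errors. By \eqref{eq:screened} they all agree with $\pty(Z)$.

The estimate \eqref{eq:screened} also holds at the vertices of $\alpha_2''$ for the restriction of $A$ to the left half of $R$. So $\pty(Z)\approx\xi$, where $\xi\in[0,1]$ depends only on the potentials in the left half. Using the right contact instead, $\pty(Z)\approx\xi'$, where $\xi'\in[0,1]$ depends only on the potentials in the right half. By independence,
\[
\Ex|\xi-\Ex\xi'|\le\Ex|\xi-\xi'|\approx0 .
\]
Thus $\pty(Z)$ is non-random up to a negligible error.

For facing arcs, Lemma~\ref{lem:rank} gives $\pty(Z)\approx\norm{S_{\beta\alpha}}^2\approx\tr S_{\beta\alpha}^*S_{\beta\alpha}$. By Lemma~\ref{lem:zeroone}, these quantities are all $\approx\nu$, where $\nu$ is a point of $\{0,1\}$ nearest to $\Ex\xi'$. By Lemma~\ref{lem:local}, each gap joining $\K_i$ to $\K_j$ contributes one such term to $T_{ij}$, and the rest is negligible.
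\end{proof}

\subsection{Vanishing conductance implies vanishing index}

A sequence of bars is called \emph{regular} if $m/\log(LW)\to\infty$. Along such a sequence, negligible quantities tend to zero in probability.

\begin{proposition}\label{prop:trivial}
If $\nu=0$ along a regular sequence of bars without probes, then $\FKM(E)=0$ almost surely.
\end{proposition}

\begin{proof}
\emph{Step 1: the free edge is localized.} Let $g$ be the lower gap, and take $\alpha,\beta,A^Q$ as in the proof of Lemma~\ref{lem:rank}. Since $\nu=0$, we have $G_{\beta\alpha}\approx0$. Let $x\in M_{-r}$ and $y\in M_{L+r}$ have heights at most $m/20$. They lie to the left and to the right of the bar.

By \eqref{eq:gri} with $\chi=\chi_Q$,
\[
\wG(y,x)=(G^QK_1\wG)(y,x),\qquad K_1=A^Q\chi_Q-\chi_Q\wA .
\]
The block $K_1(u,v)$ vanishes unless $1\le u_1\le r$ and $|u-v|\le r$. By \eqref{eq:height}, the terms with $u\notin\alpha'$ have a negligible sum.

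For $u\in\alpha'$, use \eqref{eq:gri} with $\chi=\chi_{R\cap\{d_g\le m/5\}}$:
\[
G^Q(y,u)=(G^QK_2G)(y,u),\qquad K_2=\chi A-A^Q\chi .
\]
The block $K_2(w,v)$ vanishes unless $v\in\beta$ or $|d_g(v)-m/5|\le r$. In both cases $G(v,u)\approx0$, by hypothesis or by \eqref{eq:shell}. Hence $\wG(y,x)\approx0$.

If $x$ or $y$ has height above $m/20$, then $\wG(y,x)\approx0$ by \eqref{eq:height}. By interpolation, $q_1(L+2r,\eta)\to0$ along the sequence, uniformly in $\eta\le\ee^{-m}$. One sufficiently large bar therefore verifies the hypothesis of Proposition~\ref{prop:criterion}, and \eqref{eq:edgeloc} holds for the free edge.

\emph{Step 2: the Fermi projections.} Let $\wP=\chi_{(-\infty,E)}(\wH)$, extended by zero outside $\Omega$. By Lemma~\ref{lem:apriori}, $E$ is almost surely not an eigenvalue of $H$ or of $\wH$. Following \cite{AG}, we write $P$ and $\wP$ as integrals of the resolvents over a rectangle that crosses the real axis along $E+\iu[-1,1]$. On this side we use the bound $\norm X\le(2/|\eta|)^{1/2}\norm X^{1/2}$, where $X$ is a block of one resolvent or of their difference, together with (H$_3$), \eqref{eq:edgeloc} and Lemma~\ref{lem:height}. On the other sides we use the Combes-Thomas estimate and \eqref{eq:gri}. This gives
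\begin{gather*}
\Ex\norm{P(x,y)}+\Ex\|\wP(x,y)\|\le C\ee^{-c|x-y|},\\
\Ex\|(P-\wP)(x,y)\|\le C\ee^{-cx_2}\qquad(x,y\in\Omega).
\end{gather*}
Two consequences hold almost surely. First, $\chi_{\{x_2>|x_1|\}}(P-\wP)$ is compact, since its blocks are summable. Second, $[\wP,U]$ is compact, just as $[P,U]$ is. Indeed $|U(x)-U(y)|\le C|x-y|/(1+|x|)$, so the part of the commutator with cell difference $x-y=b$ has expected Schatten $3$-norm at most $C|b|\ee^{-c|b|}$.

\emph{Step 3: the index.} For a continuous map $f$ of the unit circle into itself, put
\[
F_P(f)=Pf(U)P+1-P,
\]
and define $F_{\wP}(f)$ in the same way. By polynomial approximation, $f(U)$ commutes with $P$ and $\wP$ modulo compact operators. So these operators are Fredholm, and they satisfy $\Theta F\Theta^{-1}=F^*$. The parity of the dimension of their kernels depends only on the degree of $f$.

Choose $f_\uparrow$ and $f_\downarrow$ of degree one, with $f_\uparrow(U)=1$ outside the cone $\{x_2>|x_1|\}$ and $f_\downarrow(U)=1$ outside the opposite cone. The parity for $F_P(f_\uparrow)$ is $\FKM(E)$. The difference
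\[
F_P(f_\uparrow)-F_{\wP}(f_\uparrow)=P\big(f_\uparrow(U)-1\big)P-\wP\big(f_\uparrow(U)-1\big)\wP
\]
is compact by Step 2. Finally, $F_{\wP}(f_\uparrow)$ is homotopic to $F_{\wP}(f_\downarrow)=1$. Hence $\FKM(E)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}

We claim that if $\nu$ is constant along a regular sequence, then $\FKM(E)=\nu$ almost surely. Since the matrix \eqref{eq:Z} does not depend on the probes, removing them changes $\nu$ for at most finitely many bars of the sequence. So we may assume that there are no probes. If $\nu=0$, the claim is Proposition~\ref{prop:trivial}.

Suppose that $\nu=1$. Let $H^{\rm KM}$ be the disordered Kane-Mele Hamiltonian of Lemma~\ref{lem:KM}(2), with a potential independent of $V$. It satisfies Assumptions~\ref{ass:H} and \ref{ass:mix} and has index $1$. By Proposition~\ref{prop:trivial}, its number $\nu^{\rm KM}$ equals $1$ for all but finitely many bars of the sequence.

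Consider the bilayer $H\oplus H^{\rm KM}$, which satisfies Assumption~\ref{ass:H}. Along the gaps, couple the two layers by the boundary term of Lemma~\ref{lem:bilayer}. The horizontal half-plane operators are then spin-mixing, so Theorem~\ref{thm:edge}(1) applies to them. The absorbing half-plane operators are direct sums, and inherit the conclusion of Theorem~\ref{thm:edge}(2) from the two layers. Therefore Propositions~\ref{prop:nu} and \ref{prop:trivial} apply to the bilayer.

The matrix \eqref{eq:Z} of the bilayer is $Z\oplus Z^{\rm KM}$, and
\[
\pty\big(Z\oplus Z^{\rm KM}\big)\le\big(1-\pty(Z)\big)+\big(1-\pty(Z^{\rm KM})\big)\approx0 .
\]
So the bilayer eventually has $\nu=0$, and its index vanishes by Proposition~\ref{prop:trivial}. The index \eqref{eq:index} is additive modulo $2$ under direct sums. Hence $\FKM(E)=1$, and the claim is proved.

Every regular sequence has a subsequence with constant $\nu$. So $\FKM(E)$ is almost surely constant, and no regular sequence can have $\nu\ne\FKM(E)$ throughout. This means that there is $\kappa>0$ such that $\nu=\FKM(E)$ whenever $m\ge\kappa\log(LW)$. For these bars, \eqref{eq:main} is Proposition~\ref{prop:nu}; we may take first moments because $T_{ij}\le CLW$. For all other bars $(LW)^\kappa\ee^{-m}\ge1$, and \eqref{eq:main} holds trivially after increasing $p$. \qed

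\appendix

\section{The Kane-Mele model}\label{app:KM}

We use the Kane-Mele Hamiltonian in the form given in \cite[Appendix A]{MPT}, with $N=2$ and range $1$. Nearest neighbours on the honeycomb structure are coupled by $t+\iu\lambda_{\rm R}\,\mathbf m\cdot\mathbf s$, where $\mathbf m$ is a unit vector in the plane that depends on the bond. Next-to-nearest neighbours are coupled by $\pm\iu\lambda_{\rm SO}s_z$; they lie in the same sublattice, in cells that differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$. There is also a staggered potential of strength $\lambda_v$.

\begin{lemma}\label{lem:KM}
\begin{enumerate}[label={\rm(\arabic*)}]
\item If $t\lambda_{\rm SO}\lambda_{\rm R}\ne0$, the Kane-Mele Hamiltonian satisfies Assumption~\ref{ass:mix}.
\item For every $E$ there is a Kane-Mele Hamiltonian with an Anderson potential that satisfies Assumptions~\ref{ass:H} and \ref{ass:mix} and has $\FKM(E)=1$.
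\end{enumerate}
\end{lemma}

\begin{proof}
(1) We treat $\Omega=\{x_2\ge1\}$; the other half-planes are analogous. Suppose that a partition violates (M$_1$). Take two bonds $xy$ and $x'y'$ without common endpoints, with $x,x'\in X$ and $y,y'\in Y$. Then $x$ must be a neighbour of $y'$, since otherwise the corresponding $4\times4$ block would be triangular and invertible. So all bonds between $X$ and $Y$ lie in a bounded region. The complement in $\Omega$ of a large box based on the edge is connected. Hence one of the two sets, say $X$, is finite.

Let $\mathbf a$ be the lattice vector along the edge. Order the points of the honeycomb structure by a generic linear functional close to $\langle\mathbf a,\cdot\rangle$. Among the bond vectors, $\mathbf a$ is the unique largest one. Let $x\ne x'$ be the largest and the smallest element of $X$. Then $x+\mathbf a$ and $x'-\mathbf a$ lie in $Y$, and their only neighbours in $X$ are $x$ and $x'$ respectively. This gives a block of rank $4$, a contradiction.

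Suppose now that $\bigoplus_x\mathcal N(x)$ commutes with $\wH_0$, where $\mathcal N(x)=\mathbf n(x)\cdot\mathbf s$. Then $\mathcal N(x)=s_z\mathcal N(y)s_z$ for next-to-nearest neighbours $x,y$. Every vertex of $\Omega$ lies on a triangle of such bonds. So $\mathcal N(x)=s_z\mathcal N(x)s_z$, which means $\mathcal N(x)=\pm s_z$. The nearest-neighbour hopping would then commute or anticommute with $s_z$. This is impossible when $t\lambda_{\rm R}\ne0$, and (M$_2$) is proved.

(2) Take $t=1$, $\lambda_v=\lambda_{\rm R}=0$ and a small $\lambda_{\rm SO}>0$, and add the constant $E$. The Hamiltonian is then the direct sum of two time-reversed Haldane models, with a gap at $E$ and Chern numbers $\pm1$ \cite{Haldane,KM2}. The operator in \eqref{eq:index} is $F_\uparrow\oplus F_\downarrow$, where $F_\downarrow=\Theta F_\uparrow^*\Theta^{-1}$. Its kernel has dimension $\dim\ker F_\uparrow+\dim\ker F_\uparrow^*$. This is odd, because the Fredholm index of $F_\uparrow$ is the Chern number up to sign \cite{BES}.

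Now switch on a small $\lambda_{\rm R}$ and a potential uniformly distributed in a small interval. The gap stays open, so (H$_3$) holds and $P$ varies continuously in norm. The index therefore remains $1$.
\end{proof}

\begin{lemma}\label{lem:bilayer}
Let $\wH_0$ be a spin-mixing operator on a half-plane, and let $\wH_0^{\rm KM}$ be the restriction to the same half-plane of a Kane-Mele Hamiltonian with $t\lambda_{\rm SO}\lambda_{\rm R}\ne0$. In every cell of the boundary row, couple the first vertex of one layer to the first vertex of the other by the identity matrix. The resulting bilayer is spin-mixing.
\end{lemma}

\begin{proof}
A conserved spin field of the bilayer would restrict to one for $\wH_0$. So (M$_2$) holds.

Suppose that a partition violates (M$_1$). By (M$_1$) for the single layers, in each layer one of the sets $X,Y$ contains all vertices but at most one. If it is not the same set for both layers, then infinitely many coupling bonds join $X$ to $Y$, and they form a diagonal block of infinite rank. Otherwise one of the sets, say $X$, consists of a vertex $x$ of the first layer and a vertex $x'$ of the second. Choose a neighbour $y$ of $x$ in the first layer. Choose a neighbour $y'$ of $x'$ in the second layer that is not coupled to $x$; this is possible because $x'$ has at least two neighbours there. The block with rows $x,x'$ and columns $y,y'$ is triangular and has rank $4$. Both cases are contradictory.
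\end{proof}

\section{Generic ranks of a finite Green function}\label{app:generic}

Let $B$ be a finite set of vertices, $D$ any matrix on $\ell^2(B;\C^2)$, and $u$ any matrix with values in that space. For $V=(v_x)\in\R^B$ put
\[
G=(D+V)^{-1},\qquad \Phi=Gu,\qquad \Phi(x)=\chi_{\{x\}}\Phi .
\]
These are rational functions of $V$, and
\begin{equation}\label{eq:derivative}
\partial_{v_y}\Phi(x)=-G(x,y)\,\Phi(y).
\end{equation}

\begin{lemma}\label{lem:generic}
Let $b=(b(y))_{y\in B}$ be a row of $2\times2$ matrices. For Lebesgue-almost every $V$ the following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $b\,\Phi=0$, then $\Phi(y)=0$ for every $y$ such that $b(y)$ is invertible.
\item Let $B=X\sqcup Y$ and $x\in X$. Suppose that $\Phi(x)$ has rank $2$, and that $\binom{\Phi(x)}{\Phi(z)}$ has rank $2$ for $z\in X$ and rank $4$ for $z\in Y$. Then $\rank D_{XY}\le2$.
\end{enumerate}
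\end{lemma}

\begin{proof}
A rational matrix function attains its maximal rank on an open set of full measure. We take $V$ in that set for each of the finitely many matrix functions that appear below.

(a) If $b\,\Phi$ vanishes at such a $V$, it vanishes identically. By \eqref{eq:derivative}, $(bG)(y)\,\Phi(y)=0$, where $(bG)(y)=\sum_xb(x)G(x,y)$. Fix $v_y$ such that $D(y,y)+v_y$ is invertible, and let all the other potentials tend to infinity together. Then $(bG)(y)\to b(y)(D(y,y)+v_y)^{-1}$, which is invertible. So $(bG)(y)$ has maximal rank $2$. It is therefore invertible at our $V$, and $\Phi(y)=0$.

(b) The ranks in the hypothesis are constant near $V$. So for $z\in X$ we have $\Phi(z)=a_z\Phi(x)$, with a $2\times2$ matrix $a_z$ that depends smoothly on $V$. Differentiating with respect to $v_y$ for $y\in Y$ gives
\[
\big(a_zG(x,y)-G(z,y)\big)\Phi(y)=(\partial_{v_y}a_z)\,\Phi(x).
\]
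The right-hand side vanishes on $\ker\Phi(x)$, while $\Phi(y)$ maps this kernel onto $\C^2$. Hence $G(z,y)=a_zG(x,y)$ for all $z\in X$ and $y\in Y$, and so $\rank G_{XY}\le2$.

The block $G_{YY}$ is invertible, since $\det G_{YY}=\det(D+V)_{XX}/\det(D+V)\ne0$. From $(D+V)G=1$ we obtain $D_{XY}=-(D+V)_{XX}\,G_{XY}\,G_{YY}^{-1}$, which has rank at most $2$.
\end{proof}

\end{document}
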